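\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{asmp}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bz}{{\boldsymbol{\zeta}}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}

\title[Quantum diffusion in a random magnetic field]{Quantum Diffusion for the Magnetic Schr\"odinger Equation with a Random Field in the Plane}
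\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the magnetic Schr\"odinger equation on $\R^2$ for a smooth stationary Gaussian field of fixed, arbitrary strength. The vector potential is unbounded and no derivative of the field decays. We prove that the averaged phase space density of a particle of large speed $v$ is described, on the time scale $v$, by a Brownian motion of the direction of flight, and that this description persists up to times $v^{1+\kappa}$. As consequences we derive the heat equation and show that most eigenfunctions extend over many transport mean free paths. The proof uses no perturbation series. Its main step converts the random Aharonov--Bohm phases into a record of the path of the particle, which suppresses interference even between paths that cross themselves.
\end{abstract}

\maketitle

\section{Introduction}

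Let $B=\partial_1A_2-\partial_2A_1$ be a magnetic field on $\R^2$, with $A$ in the transversal gauge. This article concerns the motion of a particle of large speed $v$ under
\begin{equation}\label{eq:schr}
i\partial_tu=H^Au,\qquad u(0)=u_0,\qquad H^A:=\tfrac12\Pi^2,\quad \Pi:=-i\nabla-A .
\end{equation}
We follow the solution in phase space with the magnetic wavepacket transform of \cite{MP,FW}, measuring lengths in units of $v^2$ and velocities in units of $v$. Fix a real $g\in C_c^\infty$, supported in the unit disc, with $\|g\|_{L^2}=1$. Let $\varphi^A(y,y_0)$ be the integral of $A$ along the segment from $y_0$ to $y$. For $z=(x,\xi)\in\R^4$ put
\begin{equation}\label{eq:packet}
g_z(y):=\frac{v^3}{2\pi}\,e^{iv\xi\cdot(y-v^2x)}e^{i\varphi^A(y,v^2x)}g(y-v^2x),\qquad \T u(z):=\langle g_z,u\rangle .
\end{equation}
Then $\T:L^2(\R^2)\to L^2(\R^4)$ is an isometry, and the density $|\T u|^2$ is gauge invariant.

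If the derivatives of $B$ are $O(|y|^{-1-\epsilon})$, fast particles behave classically. Yajima \cite{Y} constructed the short-time propagator from the classical orbits. Frey and Weng \cite{FW} built a parametrix by moving wavepackets along the magnetic Hamiltonian flow, and deduced well-posedness in magnetic modulation spaces. In both works the decay serves to bound the integral of $|\nabla B|$ along an orbit. For a statistically homogeneous field this integral grows with the length of the orbit, and one has to ask what remains of the correspondence between the quantum and the classical motion. We answer this question for the following standard model, which arises for instance in the theory of the half-filled Landau level \cite{HLR,AMW}.

\begin{asmp}\label{asmp}
The field is $B=\phi*W$, where $W$ is white noise on $\R^2$ and $\phi\in C_c^\infty$ is real, radial and supported in the unit disc, with $\int\phi\ne0$.
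\end{asmp}

No smallness is assumed. The condition $\int\phi\neq0$ says that the variance of the flux through a large region is proportional to its area. In particular, $B$ has no stationary vector potential of finite variance. We set
\[
D:=\int_0^\infty\E\,[B(s,0)B(0,0)]\,ds=\frac12\int\Big(\int\phi\,dy_1\Big)^2dy_2>0 .
\]

On each unit of length the particle turns by a random angle of order $1/v$. It should therefore forget its direction after a distance $v^2$, the transport mean free path, that is, after a time $v$. The prediction of the physics literature \cite{AMW,Sh} on this scale amounts to the linear Landau equation $\partial_tf+(\cos\vartheta,\sin\vartheta)\cdot\nabla_xf=D\partial_\vartheta^2f$. It describes the law of the \emph{kinetic Brownian motion}
\begin{equation}\label{eq:kbm}
X_t=\int_0^tE_s\,ds,\qquad E_t=(\cos\Theta_t,\sin\Theta_t),\qquad \Theta_t=\Theta_0+\mathsf b_{2Dt},
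\end{equation}
where $\mathsf b$ is a standard Brownian motion independent of $\Theta_0$.

For a classical particle in a weak random force field such a limit was proved by Kesten and Papanicolaou \cite{KP} in dimension at least three. The planar case, where orbits cross themselves, is treated in \cite{DGL,KR2}, and longer times in \cite{KR1}. For waves in a static medium, Bal, Komorowski and Ryzhik \cite{BKR} obtained the limit in dimension at least three, for wavelengths so small that geometric optics remains valid throughout. That is far from our situation: heuristically, a wavepacket falls apart after a time of order $v^{-1/3}\log v$. For weak random electric potentials, the linear Boltzmann equation was derived in \cite{Sp,EY} and diffusion in \cite{ESY}; see also \cite{H}, the work \cite{BDH}, which covers the planar Anderson model, and the recent preprint \cite{QD} in dimension three. In those models the phase of the wave stays coherent over many correlation lengths. Here it changes by an amount of order one on every correlation length, however large $v$ is, so that $H^A$ is not a small perturbation of $H^0$. Rigorous results on random magnetic fields have mostly concerned Wegner estimates and localization at spectral edges \cite{U,EH}. To our knowledge, neither the Landau equation nor diffusion has previously been derived from \eqref{eq:schr}.

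We consider deterministic data $u_0\in C_c^\infty$, supported in the unit disc, such that
\begin{equation}\label{eq:data}
\|u_0\|_{L^2}=1,\qquad \|(2H^0-v^2)u_0\|_{L^2}\le v^{3/2}.
\end{equation}
An example is the single wavepacket $e^{ivy_1}g(y)$. The averaged phase space distribution at time $vT$ is the probability measure $\mu_T:=\E\,|\T u(vT)|^2\,dz$.

\begin{thm}\label{thm:main}
Under Assumption \ref{asmp} there are $\kappa>0$ and $v_0$ with the following property. Let $v\ge v_0$, let $u_0$ be as in \eqref{eq:data}, and let $E_0$ have the law of $\xi/|\xi|$ under $\mu_0$. Then for all $T\in[v^{-\kappa},v^{\kappa}]$ and all $1$-Lipschitz functions $F:\R^4\to[0,1]$,
\[
\Big|\int F\,d\mu_T-\E\,F(X_T,E_T)\Big|\le v^{-\kappa}.
\]
\end{thm}

Since $T$ may be as large as a power of $v$, the theorem reaches the diffusive regime.

\begin{cor}\label{cor:heat}
Let $v\to\infty$ and $T\to\infty$ with $T\le v^\kappa$. For every bounded continuous $F$ on $\R^2$,
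\[
\E\int F\Big(\frac{y}{v^2\sqrt T}\Big)|u(vT,y)|^2\,dy\longrightarrow\frac D{2\pi}\int F(x)\,e^{-D|x|^2/2}\,dx .
\]
\end{cor}

Thus the averaged density obeys the heat equation with diffusion constant $v^3/(2D)$. We also obtain a lower bound on the localization length, in the spirit of \cite{SSW,C}.

\begin{cor}\label{cor:loc}
Let $L_v=v^{2+\kappa/4}$. Let $n_v$ be the largest number of orthonormal eigenfunctions of $H^A$ which have at least $3/4$ of their mass in $\{|y|\le L_v\}$ and whose eigenvalues $\mathsf E$ satisfy $|\sqrt{2\mathsf E}-v|\le v^{1/4}$. Then $n_v/(L_v^2v^{5/4})\to0$ in probability as $v\to\infty$.
\end{cor}

Here $L_v^2v^{5/4}$ is the number of states that Weyl's law assigns to this disc and energy window.

\begin{rem}
The exponent $\kappa$ is very small and we have not optimized it. Theorem \ref{thm:main} concerns the averaged density; we do not prove self-averaging.
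\end{rem}

The proof has three steps. For short times the wave moves forward into a part of the field which it has not met, and the mean and variance of its deflection can be computed with correctors (Section \ref{sec:short}). This is the perturbed test function method, used for waves in time-dependent media in \cite{BPR}. Next we \emph{monitor} the particle by measuring its position and direction at short intervals. Given the outcomes, the state depends, up to gauge, only on the field along the observed path. The classical reasoning of \cite{KP,DGL} then shows that the outcomes follow \eqref{eq:kbm} (Section \ref{sec:monitor}).

The main step is to show that the monitoring has no effect (Section \ref{sec:remove}). By the Cameron--Martin theorem, a slowly varying field depending on many parameters $\theta$ can be added to $B$ almost without changing its law. It multiplies the contribution of each path by a phase $e^{i\theta\cdot J}$, where $J$ is a discretization of the current carried by the path. Averaging over $\theta$ makes contributions with different currents orthogonal. A calibration argument (Section \ref{sec:flow}) shows that a path with only transversal crossings is determined by its current, among \emph{all} admissible paths of the same duration. So the field has already recorded what the measurements would reveal. The equivalence between random phases and records of the path is familiar in physics \cite{SAI}, and sums over phase space paths were used for weak potentials in \cite{H}.

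\section{Preliminaries}

\subsection{Notation}
Throughout, $v$ is large and $\|\cdot\|$ is an $L^2$ or operator norm. Constants may depend on $\phi$, $g$, $\kappa$ and on orders of differentiation. We write $a\lesssim b$ for $a\le Cb$ and $a\lessapprox b$ for $a\le C(\log v)^Cb$. A quantity is \emph{negligible} if it is $O(v^{-k})$ for every $k$. We put $\ell:=(\log v)^2$, write $a\wedge b:=a_1b_2-a_2b_1$, and denote anticommutators by $\{\cdot,\cdot\}$. The propagator in rescaled time and its lift to phase space are
\[
U(t):=e^{-ivtH^A},\qquad \bU(t):=\T U(t)\T^* .
\]

\subsection{Magnetic potential and truncation}
The transversal gauge centred at $y_0$ is
\[
A(y,y_0):=(y-y_0)^\perp\int_0^1sB(y_0+s(y-y_0))\,ds,\qquad y^\perp:=(-y_2,y_1).
\]
In any gauge, $\nabla_y\varphi^A(y,y_0)=A(y)-A(y,y_0)$; see \cite[Section 2]{FW}. If $A$ is replaced by $A+\nabla\Phi$ and $u$ by $e^{i\Phi}u$, then $\T u$ is multiplied by $e^{i\Phi(v^2x)}$. We denote this multiplier by $e^{i\Phi}$ as well.

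A field is \emph{tame} if $\|\partial^\alpha B\|_\infty\le C_\alpha\log v$ for all $\alpha$, with fixed large constants $C_\alpha$. Let $\chi_0$ be a smooth radial cutoff, equal to $1$ for $|y|\le3$ and to $0$ for $|y|\ge4$. Let $\chi_1$ be a radial mollifier supported in the unit disc. Set
\[
\mathcal G:=\{y:\|\chi_0(\cdot-y)W\|_{H^{-2}}\le\log v\},\qquad B^\flat:=(\chi_1*\one_{\mathcal G})\,B .
\]
The field $B^\flat$ is tame, stationary and isotropic. It is odd in $W$, hence centred, and $B^\flat(y)$ depends only on $W$ within distance $5$ of $y$. By Fernique's theorem, $\mathcal G\supset\{|y|\le v^{10}\}$ outside an event of negligible probability. In particular the covariances of $B$ and $B^\flat$ differ negligibly.

Let $u^\flat$ solve \eqref{eq:schr} for $B^\flat$, and let $\chi=\chi_0(\cdot/v^9)$. Conservation of energy gives $\|[H^{A^\flat},\chi]u^\flat\|\lesssim v^{-8}$. If $\mathcal G\supset\{|y|\le v^{10}\}$, Duhamel's formula shows that both $u$ and $u^\flat$ equal $\chi u^\flat+O(v^{-6})$ up to time $v^2$, and $\T\chi u^\flat$ is the same for both fields. It therefore suffices to prove Theorem \ref{thm:main} for $B^\flat$. \emph{Until the end of that proof, $B$ stands for $B^\flat$.}

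\subsection{The wavepacket transform}
Let $B$ be tame, $|e|\le1$ and $v^{-1/2}\le a\le1$. Put
\[
p:=\Pi/v-e,\qquad Q:=(p^2+a^2)^{1/2},\qquad p^w:=p_{w_1}\cdots p_{w_j}\quad\text{for a word $w$ of length } |w|=j .
\]
Let $O$ be a product of $j$ factors $p_i$ and of functions $\beta$ with $\|\partial^\alpha\beta\|_\infty\lessapprox1$ for all $\alpha$. Then
\begin{equation}\label{eq:elliptic}
\|Ou\|\lessapprox\|Q^ju\|,\qquad |\langle u,Ou\rangle|\lessapprox\langle u,Q^ju\rangle ,
\end{equation}
without logarithms if $O=p^w$. Indeed, $[p_1,p_2]=iv^{-2}B$ and $[p_i,\beta]=-iv^{-1}\partial_i\beta$. Reordering factors and inducting on $j$ gives $\sum_{|w|=j}\|p^wu\|^2=\langle u,(p^2)^ju\rangle+o(\|Q^ju\|^2)$, and the first bound follows. The second follows by interpolating between the bounds for $O$ and $O^*$.

Let $\Sigma:=\{(x,\xi):||\xi|-1|\le v^{-1/4}\}$ be the energy shell.

\begin{lem}\label{lem:packets}
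Let $B$ be tame.
\begin{enumerate}
\item For $|w|=j\ge1$,
\begin{align*}
\|(\xi-e)^w\T u-\T p^wu\|&\lessapprox v^{-1}\|Q^{j-1}u\|,\\
\|p^w\T^*f-\T^*(\xi-e)^wf\|&\lessapprox v^{-1}\|(|\xi-e|+a)^{j-1}f\| .
\end{align*}
\item If $\lambda$ is a Lipschitz map from $\R^4$ to a Hilbert space, then $\|[\lambda,\T\T^*]\|\lessapprox v^{-1}\operatorname{Lip}\lambda$.
\item Let $f$ be obtained from $\T u_0$ by applying at most $v^{1/3}$ operators $\bU(t)\one_\Sigma$, interspersed with multiplications by Hilbert space valued functions of norm at most $1$. Then $\|\one_{\Sigma^c}f\|\le3v^{-1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $\Pi/v-\xi$ acts on \eqref{eq:packet} by applying $v^{-1}(-i\nabla-A(y,v^2x))$ to the window $g(y-v^2x)$. After $k$ applications the window is still independent of $\xi$, is supported in the same disc, and is $\lessapprox v^{-k}$. By Plancherel's theorem in $\xi$, the transform with this window has norm $\lessapprox v^{-k}$. Part (1) follows by expanding products with $p=(\xi-e)+(\Pi/v-\xi)$.

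Integration by parts gives $|\langle g_z,g_{z'}\rangle|\lessapprox v^6(1+v|\xi-\xi'|)^{-4}$, and this kernel vanishes for $|x-x'|>2v^{-2}$. Schur's test gives (2).

Let $\mathcal E(f):=\|(|\xi|^2-1)f\|$. We use (1) with $e=0$ and $a=1$. Then \eqref{eq:data} gives $\mathcal E(\T u_0)\le2v^{-1/2}$. Since $U(t)$ commutes with $\Pi^2$, we also get $\mathcal E(\bU(t)\one_\Sigma f)\le\mathcal E(f)+v^{-0.9}\|f\|$. The multiplications do not increase $\mathcal E$, and $\|\one_{\Sigma^c}f\|\le v^{1/4}\mathcal E(f)$. This proves (3).
\end{proof}

\section{The Limiting Phase Space Flow}\label{sec:flow}

\subsection{Scales and regular curves}
A diffusion on a compact manifold whose smooth coefficients satisfy the parabolic H\"ormander condition has a transition density bounded by $Ct^{-k_1}$ for $t\le1$, for some $k_1>0$ \cite{KS}. This applies to $(X,\Theta)$ modulo $2\pi$. Hence the transition density of $(X,E)$ is at most $C\min(t,1)^{-k_1}$. We fix $\kappa:=10^{-9}/(k_1+7)$. Given $T\in[v^{-\kappa},v^\kappa]$, we introduce the scales
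\[
\eta:=v^{-\kappa},\quad \rho:=\eta^{k_1+7},\quad h:=\rho^3,\quad \Delta\in[\rho^{100},2\rho^{100}],\quad r:=\Delta^{10},\quad \tau\in[r^{20},2r^{20}],
\]
chosen so that $N:=T/\Delta$ and $M:=\Delta/\tau$ are integers. We put $K:=NM$. The particle will be monitored at intervals $\Delta$ with precision $r$, and its current will be recorded with resolution $\tau$. Note that $\tau\ge v^{-10^{-4}}$.

A curve $(X,E):[0,T]\to\R^2\times S^1$ with $\dot X=E$ is \emph{regular} if
\begin{enumerate}
\item[(i)] $|E_t-E_s|\le|t-s|^{1/3}$ whenever $|t-s|\le h$;
\item[(ii)] $|E_t\wedge E_s|\ge20\rho$ whenever $|t-s|>h$ and $|X_t-X_s|\le2h^2$.
\end{enumerate}

\begin{lem}\label{lem:regular}
The curve \eqref{eq:kbm} is regular with probability at least $1-\eta^4$.
\end{lem}

\begin{proof}
Outside an event of negligible probability, (i) holds and $|E_t-E_s|\le1/2$ for $|t-s|\le3\eta$. Then a pair $s,t$ violating (ii) must have $|t-s|>3\eta$. Rounding it down to $h\mathbb Z$ gives $s',t'$ with $|t'-s'|\ge\eta$, $|X_{t'}-X_{s'}|\le3h$ and $|E_{t'}\wedge E_{s'}|\le22\rho$. By the Markov property, the probability that such a pair exists is $\lesssim(T/h)^2h^2\rho\,\eta^{-k_1}\le\eta^5$.
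\end{proof}

Let $\delta\le\Delta$. For $\zeta=(x,e)$ and $\zeta'=(x',e')$ in $\R^2\times S^1$ we write $\zeta\to_\delta\zeta'$ if
\[
|e'-e|\le\delta^{0.48},\qquad |x'-x-\delta e|\le\delta^{1.48}.
\]
A \emph{$\delta$-chain} is a sequence $\zeta_0\to_\delta\dots\to_\delta\zeta_n$ with $|x_0|\le\delta$ and $n\delta\le T$. It stays in $|x|\le2T$. It \emph{follows a curve within $\epsilon$} if $|x_k-X_{k\delta}|+|e_k-E_{k\delta}|\le\epsilon$ for all $k\le n$. It is \emph{regular} if it follows a regular curve within $h^3$. A regular chain satisfies
\begin{align}
|x_j-x_k-(j-k)\delta e_k|&\le3\rho|j-k|\delta &&\text{if }|j-k|\delta\le h,\label{eq:R1}\\
|e_j\wedge e_k|&\ge19\rho &&\text{if }|j-k|\delta>h\text{ and }|x_j-x_k|\le h^2.\label{eq:R2}
\end{align}
We call $(j,k)$ a \emph{crossing pair}, and $k$ a \emph{crossing index}, if $|j-k|>10$ and $|x_j-x_k|\le10\delta$.

\begin{lem}\label{lem:crossing}
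A regular $\delta$-chain has at most $\rho^{-8}$ crossing indices.
\end{lem}

\begin{proof}
By \eqref{eq:R1}, a crossing pair $(j,k)$ has $|j-k|\delta>h$, so \eqref{eq:R2} applies to it. Let $(j',k')$ be another crossing pair with $|j'-j|,|k'-k|\le h/\delta$, and let $n=|j'-j|+|k'-k|$. By \eqref{eq:R1},
\[
|(j'-j)e_j-(k'-k)e_k|\le20+3\rho n .
\]
Taking wedge products with $e_j$ and with $e_k$ gives $19\rho n\le40+6\rho n$, so $n\le4/\rho$. All pairs of indices are covered by $O(T^2/h^2)$ squares of side $h/\delta$. Hence there are $O(\eta^{-2}\rho^{-7})$ crossing indices.
\end{proof}

\subsection{A regular chain is determined by its current}
Let $(\chi_q)_{q\in\tau\mathbb Z^2}$ be a partition of unity of the form $\chi_q=\chi((\cdot-q)/\tau)$, where $\chi\ge0$ is smooth and supported in $(-1,1)^2$. Let $\Lambda:=\tau\mathbb Z^2\cap\{|q|\le4T\}$ and $m:=2|\Lambda|\le\tau^{-3}$. Define
\[
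\bj(x,\xi):=\Big(\chi_q(x)\frac{\xi}{|\xi|}\Big)_{q\in\Lambda}\in\R^m,\qquad
\mathcal N(x,e):=\Big\{(x',\xi):|x'-x|\le2\tau,\ \Big|\frac\xi{|\xi|}-e\Big|\le\tau^{0.48}\Big\}.
\]
The set of \emph{records} of a $\tau$-chain $\bz=(\zeta_0,\dots,\zeta_K)$ is the compact convex set
\[
\J(\bz):=[-\tau^{10},\tau^{10}]^m+\tau\sum_{k<K}\operatorname{conv}\bj(\mathcal N(\zeta_k)).
\]
In the next statement the second chain is arbitrary. A priori it could retrace its steps and erase part of its own current.

\begin{prop}\label{prop:rigid}
Let $\bz$ and $\bz'$ be $\tau$-chains with $K$ steps and with a common record. If $\bz$ is regular, then $|\zeta_k-\zeta_k'|\le3\tau^{0.1}$ for all $k$.
\end{prop}

\begin{proof}
\emph{Step 1: calibration.} Let $J$ be the common record. There are probability measures $\pi_k$ on $\mathcal N(\zeta_k)\cap\{|\xi|=1\}$ with $J_q=\tau\sum_{k<K}\int\chi_q(x)\xi\,d\pi_k+O(\tau^{10})$. Call $q$ \emph{simple} if $I_q:=\{k:|x_k-q|\le4\tau\}$ is nonempty and has diameter at most $20$. In that case choose $\iota(q)\in I_q$ and put $n_q:=e_{\iota(q)}$. Otherwise put $n_q:=0$; then every element of $I_q$ is a crossing index. Set
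\[
\pi_{kq}:=\int\chi_q\,d\pi_k,\qquad d_{kq}:=\int\chi_q\,(1-n_q\cdot\xi)\,d\pi_k\ge0 .
\]
Define $\pi'_{kq}$ and $d'_{kq}$ likewise from $\bz'$, with the same $n_q$. Computing $\tau^{-1}\sum_{q\in\Lambda'}n_q\cdot J_q$ in two ways gives, for every $\Lambda'\subset\Lambda$,
\begin{equation}\label{eq:calib}
\sum_k\sum_{q\in\Lambda'}(\pi_{kq}-d_{kq})=\sum_k\sum_{q\in\Lambda'}(\pi'_{kq}-d'_{kq})+O(1).
\end{equation}
If $k$ is not a crossing index and $\pi_{kq}>0$, then $q$ is simple, $|\iota(q)-k|\le20$ and $d_{kq}\lesssim\tau^{0.96}\pi_{kq}$. By Lemma \ref{lem:crossing}, $\sum d_{kq}\lesssim K\tau^{0.96}+\rho^{-8}\lesssim\tau^{-0.05}$. Since $\sum_q\pi_{kq}=\sum_q\pi'_{kq}=1$, the case $\Lambda'=\Lambda$ gives $\sum d'_{kq}\lesssim\tau^{-0.05}$.

\emph{Step 2: $\bz'$ stays on $\bz$.} Call $(k,q)$ \emph{aligned} if $\pi'_{kq}>0$, $q$ is simple and $|n_q-e_k'|\le\tau^{0.1}$. All other pairs have $d'_{kq}\ge\tau^{0.2}\pi'_{kq}/8$. Their total weight $\sum\pi'_{kq}$ is therefore $O(l_0)$, where $l_0:=\tau^{-0.25}$. So every $k\le K$ lies within $O(l_0)$ of some $\tilde k$ that belongs to an aligned pair $(\tilde k,\tilde q)$. With $j(k):=\iota(\tilde q)$ we get
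\begin{equation}\label{eq:jk}
|x'_k-x_{j(k)}|\lesssim l_0\tau,\qquad |e'_k-e_{j(k)}|\le2\tau^{0.1}.
\end{equation}

\emph{Step 3: synchronization.} By \eqref{eq:R1} and \eqref{eq:R2},
\begin{equation}\label{eq:embedded}
|x_i-x_j|\le h^2,\ |e_i-e_j|\le\rho\quad\Longrightarrow\quad|i-j|\tau\le2|x_i-x_j| .
\end{equation}
Thus $|\iota(q)-j(k)|\lesssim l_0$ for every aligned pair $(k,q)$. Apply \eqref{eq:calib} to the set of simple $q$ with $\iota(q)\le j$, where $0\le j\le K$. The left side is $j+O(\tau^{-0.05})$. Up to $O(l_0)$, the right side lies between the two numbers $\#\{k:j(k)\le j\pm Cl_0\}$. Hence
\begin{equation}\label{eq:count}
\#\{k:j(k)\le j\}=j+O(l_0).
\end{equation}
Let $l:=\lceil\tau^{-0.3}\rceil$. If $l\le k'-k\le2l$, then \eqref{eq:jk} shows that \eqref{eq:embedded} applies to $j(k)$ and $j(k')$, and that $(x_{j(k')}-x_{j(k)})\cdot e_{j(k)}\ge l\tau/2$. By \eqref{eq:R1}, $j(k')>j(k)$. This inequality extends to all $k'\ge k+l$, so that $\#\{k':j(k')\le j(k)\}=k+O(l)$. With \eqref{eq:count} we find $j(k)=k+O(l)$. Therefore $|\zeta_{j(k)}-\zeta_k|\lesssim\tau^{0.18}$, and \eqref{eq:jk} finishes the proof.
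\end{proof}

\section{Phase Space Approximation for Short Times}\label{sec:short}

\subsection{A forward evolution}
Fix $e\in S^1$ and $\delta\in[\tau,\Delta]$, and use coordinates in which $e=(1,0)$. Put
\[
\varepsilon:=\delta^{0.49},\qquad a:=\delta^{0.495},\qquad n_0:=\lceil10^6/\kappa\rceil,\qquad\text{so that }(a/\varepsilon)^{n_0}\le v^{-5000}.
\]
Let $p$ and $Q$ be as above. We use the distance travelled, $s=v^2t$, as time variable. The generator is then $\cH:=H^A/v$, and for a function $\beta$ we have
\begin{equation}\label{eq:comm}
\begin{gathered}
i[\cH,\beta]=\partial_1\beta+\nabla\beta\cdot p-\tfrac i{2v}(\partial_1^2+\partial_2^2)\beta,\qquad i[\cH,p^2]=-\tfrac1v\{B,p_2\},\\
i[\cH,p_1]=\tfrac1{2v}\{B,p_2\},\qquad i[\cH,p_2]=-\tfrac1{2v}\{B,1+p_1\}.
\end{gathered}
\end{equation}
We damp all velocities at distance more than $\varepsilon$ from $e$ by setting
\[
\Gamma:=(p^2/\varepsilon^2)^{n_0},\qquad S(s):=e^{-s(i\cH+\Gamma)} .
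\]
Since $\cH$ is symmetric and $\Gamma$-bounded with relative bound zero, $S$ is a contraction semigroup. Its generator is an elliptic differential operator. We write $\psi(s):=S(s)\psi_0$ and $\langle O\rangle:=\langle\psi,O\psi\rangle$. We call $\psi_0\in C_c^\infty$ \emph{collimated} if $\|Q^k\psi_0\|\le C_k\varepsilon^k$ for all $k\ge0$.

\begin{lem}\label{lem:forward}
Let $B$ be tame. If $\psi_0$ is collimated, then $\|Q^k\psi(s)\|\lesssim\varepsilon^k$ for all $k$ and $s\ge0$. Moreover, for every unit vector $\nu$,
\begin{equation}\label{eq:weight}
\|e^{\nu\cdot y}S(s)e^{-\nu\cdot y}\|\le e^{s(\nu\cdot e+\varepsilon)} .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:comm} and \eqref{eq:elliptic}, $|\langle[\cH,Q^{2k}]\rangle|\lessapprox v^{-1}\langle Q^{2k-1}\rangle$. Since $\Gamma\ge1$ on the spectral set $Q\ge2\varepsilon$,
\[
\tfrac d{ds}\langle Q^{2k}\rangle\le\langle\varepsilon Q^{2k-1}-2\Gamma Q^{2k}\rangle\le-\langle Q^{2k}\rangle+C\varepsilon^{2k}.
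\]
This proves the first claim. For the second we argue as Combes and Thomas \cite{CT}. Conjugation with $e^{\nu\cdot y}$ replaces $p$ by $p+i\nu/v$; this is clear for imaginary $\nu$ and extends by analyticity. The real part of the conjugated $-i\cH$ is $\nu\cdot e+\nu\cdot p$, and
\[
\nu\cdot p\le\varepsilon/4+p^2/\varepsilon\le\varepsilon/2+C\varepsilon\Gamma .
\]
By \eqref{eq:elliptic}, conjugation changes $\Gamma$ by at most $C(v\varepsilon)^{-1}(1+\Gamma)$ in the form sense. So the conjugated $-i\cH-\Gamma$ has real part at most $\nu\cdot e+\varepsilon$.
\end{proof}

Thus $\psi$ travels with velocity $e+O(\varepsilon)$, up to exponentially small tails. By interpolation with the first claim, the same is true of every $p^w\psi$.

\begin{defi}
A tame field is \emph{quiet at $(\zeta,\delta)$}, where $\zeta=(x,e)$, if for all $f$ supported in $\{|z-\zeta|\le10\delta^2\}$,
\[
\int_0^{\delta v^2}\|\Gamma S(s)\T^*f\|\,ds\le v^{-10}\|f\| .
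\]
\end{defi}

For such $f$, the function $\T^*f/\|f\|$ is collimated by Lemma \ref{lem:packets}. If the field is quiet and $0\le t\le\delta$, Duhamel's formula gives
\begin{equation}\label{eq:US}
\|(U(t)-S(v^2t))\T^*f\|\le v^{-10}\|f\| .
\end{equation}
By Lemmas \ref{lem:packets} and \ref{lem:forward}, it follows that $\bU(t)f$ has norm at most $2v^{-10}\|f\|$ outside the set
\begin{equation}\label{eq:confine}
\{(x',\xi):|\xi-e|\le\delta^{0.485},\ |x'-x-te|\le\delta^{1.485}\}.
\end{equation}

\subsection{Averaging over the field ahead}\label{sec:avg}
In this subsection $W$ is prescribed in a half-plane $\{y_1<b\}$, and $\E$ averages over white noise in $\{y_1>b\}$. We use the gauge $A=(0,\int_{b-10}^{y_1}B)$. The datum $\psi_0$ is deterministic, collimated and supported in $\{b-d\le y_1\le b-10\}$. For $4(d+\ell)\le s_0\le s_1\le\delta v^2$ put
\[
\I[O]:=\int_{s_0}^{s_1}\E\langle O\rangle\,ds,\qquad m_j:=\sup_{s_0\le s\le s_1}\E\langle Q^j\rangle .
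\]
Let $\mathcal B$ be the class of fields $\beta(y)=\beta_0(W(\cdot+y))$ with the following properties: $\beta_0$ has mean zero under white noise on the whole plane, $\beta(y)$ depends only on $W$ in $\{y':y_1'\ge y_1-5\}$, and $\|\partial^\alpha\beta\|_\infty\lessapprox1$ for all $\alpha$. It contains $B$. It is stable under derivatives, under centred products, and under the map
\[
\beta\mapsto\beta^+:=\int_0^\ell\beta(\cdot+te)\,dt .
\]

\begin{lem}\label{lem:avg}
Let $\beta\in\mathcal B$ and $|w|=j$, and fix any $k'>0$. Then
\begin{equation}\label{eq:corrector}
\I[\beta p^w]=\I\Big[\nabla\beta^+\cdot p\,p^w-\tfrac i{2v}\big((\partial_1^2+\partial_2^2)\beta^+\big)p^w+\beta^+\,i[\cH,p^w]\Big]+\mathcal R,
\end{equation}
where $|\mathcal R|\lessapprox m_j+\I[\Gamma Q^j]+v^{-k'}$. Moreover,
\begin{equation}\label{eq:avg}
|\I[\beta p^w]|\lessapprox m_j+\I[\Gamma Q^j]+v^{-1}\I[Q^{\max(j-1,0)}]+v^{-k'} .
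\end{equation}
\end{lem}

\begin{proof}
Let $\beta_\ell:=\beta(\cdot+\ell e)$. We first show that $\E\langle\beta_\ell p^w\rangle$ is negligible for $s_0\le s\le s_1$. Take a smooth partition of unity with $\tilde\chi_n$ supported in $\{|y_1-n|\le1\}$. By \eqref{eq:weight} with $\nu=\pm e$, only the terms with $b\le n\le b+3v^2$ matter.

For such $n$, resample $W$ in $\{y_1>n+\ell/2\}$ and mark the resulting objects by primes. The potentials $A$ and $A'$ agree for $y_1<c:=n+\ell/2-5$, and $|\partial^\alpha(A-A')|\lessapprox1+|y_1-c|$. Hence $\psi-\psi'$ solves the equation of $\psi$ with zero datum and a source $G$ supported in $\{y_1\ge c\}$, and $\|e^{c-y_1}G\|\le v^C$ by Lemma \ref{lem:forward}. By \eqref{eq:weight} with $\nu=-e$, the norm of $\psi-\psi'$ on the support of $\tilde\chi_n$ is at most $v^Ce^{-\ell/2}$, which is negligible. With $O=\tilde\chi_n\beta_\ell p^w$, it follows that
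\[
\langle\psi,O\psi\rangle-\langle\psi',O\psi'\rangle=\langle\psi-\psi',O\psi\rangle+\langle O^*\psi',\psi-\psi'\rangle
\]
is negligible. On the support of $\tilde\chi_n$ we have $p=p'$, while $\beta_\ell$ is centred and independent of $W'$. So $\E\langle\psi',O\psi'\rangle=0$, which proves the claim.

Now integrate $\frac d{ds}\E\langle O\rangle=\E\langle i[\cH,O]-\{\Gamma,O\}\rangle$ for $O=\beta^+p^w$, using \eqref{eq:comm} and $\partial_1\beta^+=\beta_\ell-\beta$. The boundary terms are $\lessapprox m_j$. By \eqref{eq:elliptic},
\[
|\langle\{\Gamma,O\}\rangle|\lessapprox\varepsilon^{-2n_0}\langle Q^{j+2n_0}\rangle\lesssim\langle\Gamma Q^j\rangle+v^{-2}\langle Q^j\rangle .
\]
This gives \eqref{eq:corrector}.

By Lemma \ref{lem:forward}, the spectral set $Q>1$ contributes negligibly to all moments. So the right side of \eqref{eq:avg} does not increase with $j$, up to negligible terms. It bounds every term on the right of \eqref{eq:corrector} except the first. That term has the same form as the left side, with words of length $j+1$. We iterate until the words are so long that the trivial bound $v^2\varepsilon^{|w|}$ is below $v^{-k'}$. This proves \eqref{eq:avg}.
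\end{proof}

\begin{prop}\label{prop:meanvar}
Let $\gamma:=\E\int_0^{s_1}\|\Gamma\psi\|\,ds$. Then
\[
\Big|\big[\E\langle p_2\rangle\big]_{s_0}^{s_1}\Big|+\Big|\big[\E\langle p^2\rangle\big]_{s_0}^{s_1}-2D\,\frac{s_1-s_0}{v^2}\,\|\psi_0\|^2\Big|\lessapprox\delta\varepsilon+\gamma .
\]
\end{prop}

\begin{proof}
By \eqref{eq:comm}, the two increments equal $-v^{-1}\operatorname{Re}\I[B+Bp_1]$ and $-2v^{-1}\operatorname{Re}\I[Bp_2]$, up to $O(\gamma)$. Write $\approx$ for equality up to an error $\lessapprox v(\delta\varepsilon+\gamma)$. Let $\beta\in\mathcal B$. By \eqref{eq:avg} and Lemma \ref{lem:forward}, $\I[\beta p^w]\approx0$ if $|w|\ge2$, and $v^{-1}\I[\beta p^w]\approx0$ for all $w$. Also $v^{-1}\I[Q]\approx0$. Let $c(\beta)$ be the mean of $\beta^+B$ under white noise on the whole plane. Then \eqref{eq:corrector} and \eqref{eq:comm} give successively
\[
\I[\beta p_1]\approx0,\qquad \I[\beta p_2]\approx-v^{-1}\I[\beta^+B]\approx-v^{-1}c(\beta)\,\I[1],\qquad \I[B]\approx\I[\partial_2B^+p_2].
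\]
The covariance $R$ of $B$ is radial, so $\partial_2R$ vanishes on the first axis and $c(\partial_2B^+)=0$. On the other hand, $c(B)=\int_0^\ell R(te)\,dt$ differs negligibly from $D$. Finally, $\I[1]=(s_1-s_0)(\|\psi_0\|^2+O(\gamma))$.
\end{proof}

\subsection{Quiet fields are typical}
We return to white noise on the whole plane. The next result limits the deflection of all states at once, including states that depend on the field.

\begin{prop}\label{prop:quiet}
For each $\zeta$ and $\delta\in[\tau,\Delta]$, the field $B$ is quiet at $(\zeta,\delta)$ with probability at least $1-v^{-1000}$.
\end{prop}

\begin{proof}
Let $|z-\zeta|\le10\delta^2$ and $\psi_0=g_z/\|g_z\|$. Place the origin at the centre of $g_z$, and condition on $W$ in $\{y_1<20\}$. We are then in the setting of Section \ref{sec:avg} with $b=20$, $d=21$ and $s_0=4(d+\ell)$. Fix $k=2n_0$. Initially $\langle Q^{2k}\rangle\lesssim a^{2k}$. Since $\frac d{ds}\langle Q^{2k}\rangle\lessapprox(va)^{-1}\langle Q^{2k}\rangle$, this persists up to time $s_0$.

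In $i[\cH,Q^{2k}]$ move the factor $B$ to the left. The result is a linear combination of operators $v^{-1}a^{2n}Bp^w$ with $2n+|w|=2k-1$, plus a remainder that is $\lessapprox v^{-2}Q^{2k-2}$ in the form sense. By \eqref{eq:avg} and $Q\ge a$,
\[
\E\langle Q^{2k}\rangle(s_1)+2\I[\Gamma Q^{2k}]\le Ca^{2k}+(\log v)^C\Big(\frac{m_{2k}+\I[\Gamma Q^{2k}]}{va}+\frac\delta{a^2}\,m_{2k}\Big)
\]
for all $s_1\in[s_0,\delta v^2]$. As $\delta/a^2=\delta^{0.01}$, the last terms can be absorbed, and $m_{2k}\lesssim a^{2k}$. Hence $\E\|\Gamma\psi(s)\|^2\lesssim(a/\varepsilon)^{4n_0}\le v^{-20000}$ for $0\le s\le\delta v^2$. By the Cauchy--Schwarz inequality,
\[
\int_0^{\delta v^2}\|\Gamma S(s)\T^*f\|\,ds\le v\|f\|\Big(\int_0^{\delta v^2}\!\!\int_{|z-\zeta|\le10\delta^2}\|\Gamma S(s)g_z\|^2\,dz\,ds\Big)^{1/2}.
\]
Since $\|g_z\|\le v^3$, Markov's inequality finishes the proof.
\end{proof}

\section{The Monitored Evolution}\label{sec:monitor}

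Let $\mathcal Z$ be a maximal $r/10$-separated subset of $\R^2\times S^1$. Choose a map $\lambda=(\lambda_\zeta):\R^4\to\ell^2(\mathcal Z)$ with $\operatorname{Lip}\lambda\lesssim1/r$, $|\lambda|\le1$, and $|\lambda|=1$ on $\Sigma$, such that $\lambda_\zeta\ge0$ is supported in $\{|z-\zeta|\le r\}$. For finite sequences $\bz$ in $\mathcal Z$ define recursively
\[
f_{\zeta_0}:=\lambda_{\zeta_0}\one_\Sigma\T u_0,\qquad f_{\bz\zeta'}:=\lambda_{\zeta'}\one_\Sigma\bU(\Delta)f_\bz,\qquad P(\bz):=\E\|f_\bz\|^2 .
\]
Thus $P(\bz)$ is the probability of observing $\bz$, and $\sum_{\zeta'}\|f_{\bz\zeta'}\|^2\le\|f_\bz\|^2$. In this section, chains are $\Delta$-chains in $\mathcal Z$. A field is \emph{good} if it is quiet at $(\zeta,\Delta)$ and at $(\zeta,\Delta^5)$ for all $\zeta\in\mathcal Z$ with $|x|\le3T$. There are at most $r^{-4}$ such points, so $B$ is good with probability at least $1-v^{-999}$.

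By Lemma \ref{lem:packets}(2) and (3), each application of $\one_\Sigma$ or of $\T^*$ lowers $\sum_\bz\|f_\bz\|^2$ by $O(v^{-1/2})$. For a good field, \eqref{eq:confine} shows that in each step the transitions violating $\zeta\to_\Delta\zeta'$ carry mass $O(v^{-20})$. Hence
\begin{equation}\label{eq:mass}
\sum_{\text{chains with $N$ steps}}P(\bz)\ge1-v^{-1/5}.
\end{equation}

\subsection{Dependence on the field}
For $\zeta=(x,e)\to_\Delta\zeta'=(x',e')$ in $\mathcal Z$ with $|x|\le3T$, consider the convex set
\[
\mathcal D(\zeta,\zeta'):=\{\tilde x:|\tilde x-x|<2\Delta,\ (\tilde x-x')\cdot e'<2r\}.
\]

\begin{lem}\label{lem:local}
Suppose two good fields $B$, $B'$ agree on $v^2\mathcal D(\zeta,\zeta')$, and write $A'-A=\nabla\Phi$ there. Then, for $f$ supported in $\{|z-\zeta|\le r\}$,
\[
\|\lambda_{\zeta'}(\bU'(\Delta)e^{i\Phi}f-e^{i\Phi}\bU(\Delta)f)\|\le3v^{-10}\|f\| .
\]
\end{lem}

\begin{proof}
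Let $\|f\|=1$. By gauge covariance we may use the transversal gauges centred at $v^2x$, so that $\Phi=0$. By \eqref{eq:US} it suffices to compare the forward evolutions $\psi$, $\psi'$ of $\T^*f$. Their difference solves the equation of $\psi$ with a source that vanishes on $v^2\mathcal D$. By Lemma \ref{lem:forward}, the source has norm at most $v^C$, and its part outside the disc $|y-v^2x|<2\Delta v^2$ is negligible. The remaining part is supported where $(y-v^2x')\cdot e'\ge2rv^2$. By \eqref{eq:weight} with $\nu=-e'$, its effect on the disc $|y-v^2x'|\le rv^2+1$ is at most $v^Ce^{-rv^2}$. Only this disc is seen by $\lambda_{\zeta'}\T$.
\end{proof}

A chain $(\zeta_0,\dots,\zeta_n)$ is \emph{fresh} if $n$ is not a crossing index. For $\zeta_n\to_\Delta\zeta'$ let $\omega$ be the small signed angle from $e_n$ to $e'$.

\begin{prop}\label{prop:step}
Let $n<N$. With $\bz$ ranging over the fresh chains with $n$ steps, and $\zeta'$ over their continuations,
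\[
\sum_\bz\Big(\Big|\sum_{\zeta'}\omega\,P(\bz\zeta')\Big|+\Big|\sum_{\zeta'}\omega^2P(\bz\zeta')-2D\Delta\,P(\bz)\Big|\Big)\le\Delta^{1.4}.
\]
\end{prop}

\begin{proof}
We fix the endpoint $\zeta_n=\zeta$ and choose coordinates with $\zeta=(0,(1,0))$. As there are at most $r^{-4}$ endpoints, we may discard errors whose sum over the chains ending at $\zeta$ is $O(v^{-1/5})$. Let
\[
\mathcal S'':=\{x_1>3r\},\qquad\mathcal S':=\mathcal S''\cap\{|x|<3\Delta\}.
\]
Let $W'$ and $W''$ arise from $W$ by substituting one independent copy of it on $v^2\mathcal S'$ and on $v^2\mathcal S''$, respectively. All three noises have the same law. Every quantity below is $O(v^2\|f_\bz\|^2)$, so the event that one of the three fields is not good contributes an acceptable error.

If $\bz$ is fresh, every $\mathcal D(\zeta_j,\zeta_{j+1})$ with $j<n$ has distance at least $r$ from $\mathcal S'$. For $j=n-1$ this holds by definition, and for $j<n-10$ it holds because $|x_j|>10\Delta$. For the remaining $j$ we have $(x-x_{j+1})\cdot e_{j+1}\ge\Delta/2$ for all $x\in\mathcal S'$. So Lemma \ref{lem:local} applies to $B$ and $B'$ in each of the first $n$ steps. We choose the additive constants so that consecutive functions $\Phi$ agree near $v^2x_j$. The lemma applies to $B'$ and $B''$ in the last step. Since each step is a contraction on families $(f_\bz)$, the errors add, and
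\[
\sum_{\bz,\zeta'}\Big|P(\bz\zeta')-\E\|\lambda_{\zeta'}\one_\Sigma\bU''(\Delta)\tilde f_\bz\|^2\Big|\le v^{-5},\qquad \tilde f_\bz:=e^{i\Phi}f_\bz(W).
\]
Here $\Phi$ is a primitive of $A''-A$ on $\{|y|<2rv^2\}$. Its additive constant, which contains the flux enclosed by the chain, no longer matters. We take $A''$ in the gauge of Section \ref{sec:avg} with $b=3rv^2$. Then $\psi_0:=(\T'')^*\tilde f_\bz$ is a function of $W$ alone, and $\|\psi_0\|=\|\T^*f_\bz\|$.

Condition on $W$ and apply Proposition \ref{prop:meanvar} to $\psi_0/\|f_\bz\|$, with $\delta=\Delta$, $d=5rv^2$, $s_0=\Delta^5v^2$ and $s_1=\Delta v^2$. The term $\gamma$ is acceptable by the definition of a quiet field, and so is the difference between $\|\psi_0\|^2$ and $\|f_\bz\|^2$.

At time $s_0$, apply \eqref{eq:US} at both scales $\Delta$ and $\Delta^5$. It shows that $\psi(s_0)$ is within $2v^{-10}\|f_\bz\|$ of the forward evolution at scale $\Delta^5$. By Lemma \ref{lem:forward}, $|\langle p_2\rangle|+\langle p^2\rangle\le\Delta^2\|f_\bz\|^2$ at that time.

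At time $s_1$, Lemma \ref{lem:packets}(1) lets us replace $\langle p_2\rangle$ and $\langle p^2\rangle$ by the integrals of $\xi_2$ and $|\xi-e|^2$ against $|\T''\psi|^2$. By Lemma \ref{lem:forward}, \eqref{eq:US} and the proof of Lemma \ref{lem:packets}(3), we may restrict these integrals to the intersection of $\Sigma$ with the set \eqref{eq:confine}, and replace $\T''\psi$ by $\bU''(\Delta)\tilde f_\bz$. On that intersection
\[
\sum_{\zeta'}\omega\lambda_{\zeta'}^2=\xi_2+O(\Delta^{1.45}),\qquad\sum_{\zeta'}\omega^2\lambda_{\zeta'}^2=|\xi-e|^2+O(\Delta^{1.45}).
\]
So each chain contributes $O(\Delta^{1.45}P(\bz))$, apart from the discarded errors. Summing over all chains proves the claim.
\end{proof}

\subsection{Coupling with the limiting flow}
The numbers $P(\bz)$ define a random chain, which is killed with the missing probability in each step.

\begin{prop}\label{prop:couple}
This chain can be coupled to \eqref{eq:kbm} so that, with probability at least $1-2\eta^4$, the curve is regular and the chain survives $N$ steps and follows the curve within $h^3/2$.
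\end{prop}

\begin{proof}
Sample $z$ from $\mu_0$, put $E_0=\xi/|\xi|$, and choose $\zeta_0$ with probability $\one_\Sigma(z)\lambda_{\zeta_0}(z)^2$. Then $|e_0-E_0|\le2r$. Let $\omega_n$ be the turning angle in step $n$, with $\omega_n=0$ if the chain is killed. Let $\mathfrak m_n$ and $\mathfrak v_n$ be its conditional mean and variance. We stop at the first time $\varrho$ at which the chain has been killed, or has made $N$ steps, or has more than $\rho^{-8}$ initial segments that are not fresh.

Note that $|\omega_n|\le2\Delta^{0.48}$. We use this bound at the steps that are not fresh, and Proposition \ref{prop:step} at the others, to get
\[
\E\sum_{n<\varrho}\big(|\mathfrak m_n|+|\mathfrak v_n-2D\Delta|\big)\lesssim T\Delta^{0.4}+\rho^{-8}\Delta^{0.48}\lesssim\Delta^{0.39}.
\]
Skorokhod's embedding for martingales \cite[Theorem A.1]{HH} provides a Brownian motion $\mathsf b$, independent of $(z,\zeta_0)$, and increasing times $\varsigma_n$ with $\sum_{j<n}(\omega_j-\mathfrak m_j)=\mathsf b_{\varsigma_n}$. The increment $\varsigma_{n+1}-\varsigma_n$ has conditional mean $\mathfrak v_n$ and conditional second moment $O(\Delta^{1.92})$. By the inequalities of Markov and Doob, with probability $1-O(\Delta^{0.09})$,
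\[
\sum_{n<\varrho}|\mathfrak m_n|\le\Delta^{0.3},\qquad\max_{n\le\varrho}|\varsigma_n-2Dn\Delta|\le\Delta^{0.3}.
\]
Outside an event of negligible probability, $\mathsf b$ varies by at most $\Delta^{0.12}$ on every subinterval of $[0,2DT+1]$ of length $\Delta^{0.3}$. By \eqref{eq:mass} and Lemma \ref{lem:regular}, with probability at least $1-2\eta^4$ all this holds, the chain is not killed, and the curve is regular.

On this event the chain follows the curve within $O(\eta^{-1}\Delta^{0.12})\le h^3/2$ up to time $\varrho$. By Lemma \ref{lem:crossing}, it has at most $\rho^{-8}$ initial segments that are not fresh up to that time. So $\varrho=N$.
\end{proof}

\section{Quantum Diffusion}\label{sec:remove}

\subsection{A shift of the noise}
Let $\sigma:=\tau^{-20}$. For $\theta=(\theta_q)\in\R^m$ with $|\theta|_\infty\le\sigma$ put
\[
\alpha_\theta(x):=\sum_{q\in\Lambda}\chi_q(x)\theta_q,\qquad A_\theta:=\Big(\int\phi\Big)^{-1}\phi*\big[v^{-2}\alpha_\theta(\cdot/v^2)\big].
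\]
Then $\operatorname{curl}A_\theta=\phi*\mathsf h_\theta$ with $\|\mathsf h_\theta\|\lesssim v^{-2}\sigma T/\tau$, so $\|\mathsf h_\theta\|\le v^{-1}$. This is the point where $\int\phi\ne0$ is essential. By the Cameron--Martin theorem, the law of $W+\mathsf h_\theta$ has a density with second moment $e^{\|\mathsf h_\theta\|^2}$ relative to the law of $W$. The two laws therefore have total variation distance $O(v^{-1})$, and $\Prob(W+\mathsf h_\theta\in\cdot)\le2\Prob(W\in\cdot)^{1/2}$. Outside an event of negligible probability, the truncated field of $W+\mathsf h_\theta$ is $B_\theta:=B+\operatorname{curl}A_\theta$.

Let $\T_\theta$, $U_\theta$, $\bU_\theta$ and $f^\theta_\bz$ be defined with the potential $A+A_\theta$. It differs from the transversal gauge of $B_\theta$ by the gradient of a function that is $O(v^{-1})$ on the support of $u_0$. We conclude:
\begin{enumerate}
\item[(A)] For each fixed $\theta$, the tame field $B_\theta$ is quiet at a given $(\zeta,\delta)$ with probability at least $1-3v^{-500}$.
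\item[(B)] For each fixed $\theta$, the densities $\E|\T_\theta U_\theta(T)u_0|^2$ and $(\E|f^\theta_\bz|^2)_{\bz\in\mathcal Z^{N+1}}$ are within $O(v^{-1})$ in $L^1$ of their values at $\theta=0$.
\end{enumerate}

The effect of the shift on a single realization is large. It is described by
\[
V_\theta(t):=\exp\big(-it\,(vH^A-\T^*(\theta\cdot\bj)\T)\big).
\]

\begin{lem}\label{lem:eikonal}
For $|\theta|_\infty\le\sigma$, $0\le t\le1$ and $f$ supported in $\Sigma$,
\[
\|\bU_\theta(t)f-\T V_\theta(t)\T^*f\|\lesssim\sigma v^{-1/4}\|f\| .
\]
\end{lem}

\begin{proof}
Comparing windows gives $\|\T_\theta-\T\|\lesssim\sigma v^{-2}$. Let $\|f\|=1$ and $\psi=U_\theta(t)\T_\theta^*f$. By Lemma \ref{lem:packets}(1) and conservation of energy, $\|(2v^{-2}H^{A+A_\theta}-1)\psi\|\lesssim v^{-1/4}$. The same then holds with $H^A$, and so $\|(|\xi|^2-1)\T\psi\|\lesssim v^{-1/4}$. Expanding the square gives
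\[
v(H^A-H^{A+A_\theta})\psi=\alpha_\theta(y/v^2)\cdot v^{-1}\Pi\psi+O(v^{-1}).
\]
By Lemma \ref{lem:packets}(1), and since $\alpha_\theta(y/v^2)$ varies by $O(v^{-1})$ on each window, the transform of the right side is $\alpha_\theta(x)\cdot\xi\,\T\psi+O(\sigma v^{-0.9})$. Finally, $|\alpha_\theta(x)\cdot\xi-\theta\cdot\bj|\lesssim\sigma||\xi|-1|$. Duhamel's formula gives the result.
\end{proof}

\subsection{Expansion in chains}
Partition $\Sigma\cap\{|x|\le3T\}$ into at most $\tau^{-7}$ cells $c$ of diameter at most $\tau^2$, each containing a marked point $\zeta_c=(x_c,e_c)\in\R^2\times S^1$. Let $\mathcal C$ be the union of the cells with $|x_c|\le2T$. Let $\bj_c$ equal $\bj$ on $\mathcal N(\zeta_c)$ and the constant $\bj(\zeta_c)$ elsewhere. For all $\theta\in\mathbb C^m$, define $V_{\theta,c}$ like $V_\theta$ with $\bj_c$ in place of $\bj$, and put
\[
G_\theta:=\sum_{c\subset\mathcal C}\ \sum_{c':\,\zeta_c\to_\tau\zeta_{c'}}\one_{c'}\T V_{\theta,c}(\tau)\T^*\one_c .
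\]
The essential point of the next lemma is its uniformity in $\theta$.

\begin{lem}\label{lem:uniform}
There is an event $\Omega_0$ of probability at least $1-v^{-100}$ on which
\[
\|G_\theta-\one_\Sigma\bU_\theta(\tau)\one_{\mathcal C}\|\le v^{-0.24}\qquad\text{for all }\theta\in[-\sigma,\sigma]^m .
\]
\end{lem}

\begin{proof}
The operator $V_{\theta,c}$ depends on at most $72$ coordinates of $\theta$. Take a $v^{-1}$-net, with at most $v^{73}$ points, of the vectors in $[-\sigma,\sigma]^m$ supported on these coordinates. Let $\Omega_0$ be the event that $B_\theta$ is quiet at $(\zeta_c,\tau)$ for every $c$ and every $\theta$ in the net of $c$. By (A) it has the stated probability.

Let $f$ be supported in $c\subset\mathcal C$, with $\|f\|=1$. By the \emph{leakage} of $V_\theta$ or $V_{\theta,c}$ we mean the supremum over $t\le\tau$ of the norm of $\T V(t)\T^*f$ outside the set \eqref{eq:confine} for $(\zeta_c,\tau)$. That set lies in $\mathcal N(\zeta_c)$, where $\bj=\bj_c$. By Duhamel's formula, $\|(V_\theta(t)-V_{\theta,c}(t))\T^*f\|$ is therefore at most $C\sigma$ times the leakage of either evolution.

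For $\theta$ in the net, the leakage of $V_\theta$ is $O(\sigma v^{-1/4})$ by Lemma \ref{lem:eikonal}. So that of $V_{\theta,c}$ is $O(\sigma^2v^{-1/4})$. The latter bound extends to all $\theta\in[-\sigma,\sigma]^m$, because $V_{\theta,c}(t)$ is a uniformly Lipschitz function of the coordinates on which it depends. For all such $\theta$, Lemma \ref{lem:eikonal} now shows that $\bU_\theta(\tau)f$ is within $O(\sigma^3v^{-1/4})$ of $\T V_{\theta,c}(\tau)\T^*f$. Every cell $c'$ that meets the set \eqref{eq:confine} for $t=\tau$ satisfies $\zeta_c\to_\tau\zeta_{c'}$. Summing over $c$ gives the total error $O(\tau^{-7}\sigma^3v^{-1/4})$.
\end{proof}

Choose $\mathfrak g_0\in L^2(\R)$ of norm $1$ whose Fourier transform is a Gevrey bump supported in $[-1,1]$, so that $|\mathfrak g_0(s)|\lesssim e^{-c|s|^{1/2}}$. Put $\mathfrak g(\theta):=\prod_{i=1}^m\tau^5\mathfrak g_0(\tau^{10}\theta_i)$ and
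\[
\Psi^0(\theta):=\mathfrak g(\theta)\,G_\theta^K\,\one_\Sigma\T u_0,\qquad\theta\in\R^m .
\]
For $1\le n\le N+1$, define $\Psi^n$ by inserting into this product the multiplication by $\lambda$ after $0,M,\dots,(n-1)M$ factors $G_\theta$. Each insertion adds a tensor factor $\ell^2(\mathcal Z)$. Norms of $\Psi^n$ are taken in all variables, including $\theta$. We write $\widehat\Psi^n(J)$ for the unitary Fourier transform in $\theta$.

On $\Omega_0$, for $|\theta|_\infty\le\sigma$, any product of contractions and at most $K$ factors $G_\theta$ has norm at most $2$. For every real $\theta$ it has norm at most $\tau^{-7K}\le e^{\tau^{-2}}$. Since $\int_{|\theta|_\infty>\sigma}|\mathfrak g|^2\lesssim me^{-c\tau^{-5}}$, the region $|\theta|_\infty>\sigma$ contributes negligibly to all norms below.

On $\Omega_0$, for $|\theta|_\infty\le\sigma$, we can replace the factors $G_\theta$ by $\one_\Sigma\bU_\theta(\tau)$. Indeed they act on functions supported in $\mathcal C$, so Lemma \ref{lem:uniform} applies. Removing the superfluous factors $\one_\Sigma$ by Lemma \ref{lem:packets}(3), we obtain
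\begin{equation}\label{eq:ends}
\Psi^0(\theta)=\mathfrak g(\theta)\big(\T_\theta U_\theta(T)u_0+O(v^{-1/5})\big),\qquad
\Psi^{N+1}(\theta)=\mathfrak g(\theta)\big((f^\theta_\bz)_\bz+O(v^{-1/5})\big).
\end{equation}

Expanding every $G_\theta$ writes $\Psi^n$ as a finite sum over $\tau$-chains of marked points. The operator $V_{\theta,c}(\tau)$ is entire in $\theta$. Since $\T$ is an isometry,
\[
\|V_{\theta,c}(\tau)\|\le\exp\Big(\tau\sup_{\mathcal N(\zeta_c)}(-\operatorname{Im}\theta\cdot\bj)\Big).
\]
The Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Ho} now gives an exact statement:
\begin{enumerate}
\item[(C)] The term of $\widehat\Psi^n$ that belongs to a $\tau$-chain is supported in the set of records of that chain.
\end{enumerate}
This remains true if further multipliers independent of $\theta$ are inserted in the product.

\subsection{Removing the measurements}
Let $\J\subset\R^m$ be the set of all records of regular $\tau$-chains of marked points with $K$ steps.

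\begin{lem}\label{lem:goodrecord}
We have $\E\,\one_{\Omega_0}\|\one_{\J^c}\widehat\Psi^{N+1}\|^2\lesssim\eta^4$.
\end{lem}

\begin{proof}
Modify $\Psi^{N+1}$ in two ways. Keep only the components $\bz$ that are $\Delta$-chains following a regular curve within $h^3/2$. In such a component, at the steps $nM,\dots,(n+1)M$ of the product, keep only the cells with $|\zeta_c-\zeta_n|\le\Delta^{0.48}$. Call the result $\Psi^{\mathrm{reg}}$. Every $\tau$-chain that remains follows a regular curve within $h^3/2+O(\Delta^{1/3})$, and is thus regular. By (C), $\widehat\Psi^{\mathrm{reg}}$ is supported in $\J$. It suffices to estimate $\Psi^{N+1}-\Psi^{\mathrm{reg}}$.

Fix $|\theta|_\infty\le\sigma$. If $\Omega_0$ occurs and $B_\theta$ is good, we replace $G_\theta$ by $\bU_\theta(\tau)$ as in \eqref{eq:ends} and use \eqref{eq:confine} at scale $\Delta$. This shows that the restriction on the cells costs $O(v^{-1/5})|\mathfrak g(\theta)|$. By (A), $B_\theta$ fails to be good with probability at most $v^{-499}$; on $\Omega_0$ both functions have norm at most $2|\mathfrak g(\theta)|$ in that case too. By \eqref{eq:ends}, (B) and Proposition \ref{prop:couple}, the discarded components $\bz$ have mean square norm $O(\eta^4)|\mathfrak g(\theta)|^2$. Integrate in $\theta$.
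\end{proof}

\begin{prop}\label{prop:redundant}
On $\Omega_0$, for every measurable $F:\R^4\to[0,1]$,
\[
\Big|\,\|F^{1/2}\one_\J\widehat\Psi^0\|-\|F^{1/2}\one_\J\widehat\Psi^{N+1}\|\,\Big|\le\Delta .
\]
\end{prop}

\begin{proof}
Fix $0\le n\le N$. For $J\in\J$ take the first of the finitely many regular chains with record $J$, in some fixed order, and let $z(J)$ be its point of index $nM$. Partition $\Sigma\cap\{|x|\le3T\}$ into sets $Z$ of diameter at most $\tau^{0.1}$, such that each ball of radius $5\tau^{0.1}$ meets $O(1)$ of them, and pick $z_Z\in Z$. Let $\Psi_Z$ be $\Psi^n$ with $\one_Z$ inserted after $nM$ factors $G_\theta$. The bounds on products of the $G_\theta$ and the Lipschitz bound on $\lambda$ give
\[
\Psi^n=\sum_Z\Psi_Z,\qquad\sum_Z\|\Psi_Z\|^2\lesssim1,\qquad\Big\|\Psi^{n+1}-\sum_Z\Psi_Z\otimes\lambda(z_Z)\Big\|\lesssim\tau^{0.1}/r .
\]
Let $J\in\J$ and $\widehat\Psi_Z(J)\ne0$. By (C), $J$ is a record of a chain whose cell of index $nM$ meets $Z$. By Proposition \ref{prop:rigid}, $|z_Z-z(J)|\le5\tau^{0.1}$. So for each $J\in\J$ only $O(1)$ sets $Z$ contribute, and for these $|\lambda(z_Z)-\lambda(z(J))|\lesssim\tau^{0.1}/r\lesssim r$. By the Cauchy--Schwarz inequality,
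\[
\big\|\one_\J\big(\widehat\Psi^{n+1}-\widehat\Psi^n\otimes\lambda(z(J))\big)\big\|\lesssim r .
\]
Since $\lambda(z(J))$ is a unit vector, $\|F^{1/2}\one_\J\widehat\Psi^n\|$ changes by $O(r)$ from $n$ to $n+1$. The total change is $O(Nr)\le\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the following chain of inequalities we use, in this order: (B) and \eqref{eq:ends} with Plancherel's theorem; Proposition \ref{prop:redundant} and Lemma \ref{lem:goodrecord}; \eqref{eq:ends} and (B) again; and Proposition \ref{prop:couple}.
\begin{align*}
\int F\,d\mu_T&\ge\E\,\one_{\Omega_0}\|F^{1/2}\one_\J\widehat\Psi^0\|^2-Cv^{-1/5}\\
&\ge\E\,\one_{\Omega_0}\|F^{1/2}\Psi^{N+1}\|^2-C\eta^4\\
&\ge\sum_{\bz\in\mathcal Z^{N+1}}P(\bz)F(\zeta_N)-C\eta^4\\
&\ge\E\,F(X_T,E_T)-C\eta^4 .
\end{align*}
Since $\mu_T$ is a probability measure, the same inequality for $1-F$ gives the matching upper bound. For large $v$ we have $C\eta^4\le v^{-\kappa}$.
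\end{proof}

From now on $B$ is again the Gaussian field of Assumption \ref{asmp}.

\begin{proof}[Proof of Corollary \ref{cor:heat}]
It\^o's formula gives $DX_T=E_0-E_T+\int_0^TE_t^\perp\,d\Theta_t$. The quadratic variation of the last term, divided by $T$, tends to $D$ times the identity matrix. By the martingale central limit theorem, $X_T/\sqrt T$ converges to the centred Gaussian with covariance $D^{-1}I$. By rotation invariance, the convergence is uniform in $E_0$. The $x$-marginal of $|\T u|^2$ is the rescaling of $|u|^2$ convolved with a probability density on the unit disc. So Theorem \ref{thm:main}, applied to $F(x/\sqrt T)$, gives the claim for bounded Lipschitz $F$. This implies weak convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loc}]
Let $T=v^\kappa$, and put
\[
\mathcal O:=\{|x|\le2v^{\kappa/4},\ ||\xi|-1|\le2v^{-3/4}\},\qquad\mathsf P:=\T^*\one_{\mathcal O}\T .
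\]
We may assume $\mathcal G\supset\{|y|\le v^{10}\}$. Let $\psi$ be one of the eigenfunctions. The proof of Lemma \ref{lem:packets}(1), which is local in $x$, gives $\|(|\xi|^2-2\mathsf E/v^2)\T\psi\|_{L^2(|x|\le2v^{\kappa/4})}\lessapprox v^{-1}$. Hence $t:=\langle\psi,\mathsf P\psi\rangle\ge3/4-o(1)$.

Write $\mathsf P\psi=t\psi+\psi^\perp$. Then $\|\psi^\perp\|^2\le t-t^2$, because $0\le\mathsf P\le1$. As $U(T)$ preserves the span of $\psi$ and its complement, $|\langle\psi,\mathsf PU(T)\mathsf P\psi\rangle|\ge2t^2-t\ge1/3$. Summing the squares over an orthonormal family gives
\[
n_v\le9\|\mathsf PU(T)\mathsf P\|_{HS}^2\le9\int_{\mathcal O}\|\one_{\mathcal O}\T U(T)g_z\|^2\,dz .
\]
By stationarity and gauge covariance, the expectation of the integrand is at most $\|g_z\|^2\mu_T(|x|\le4v^{\kappa/4})$, where $\mu_T$ belongs to the datum $e^{iv\xi\cdot y}g(y)$. This datum satisfies \eqref{eq:data}. Since $v^{\kappa/4}=o(\sqrt T)$, Theorem \ref{thm:main} and the central limit theorem above show that this probability tends to zero, uniformly in $z\in\mathcal O$. Finally, $\|g_z\|^2|\mathcal O|\lesssim L_v^2v^{5/4}$, and Markov's inequality completes the proof.
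\end{proof}

\end{document}
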